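\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\dd}{\sqrt{-1}\partial \bar{\partial}}
\renewcommand{\Im}{\mathrm{Im}}
\renewcommand{\Re}{\mathrm{Re}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
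\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[The line bundle mean curvature flow through singularities]{Convergence of the line bundle mean curvature flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the line bundle mean curvature flow with no restriction on the initial data. On any compact K\"ahler manifold the flow has a unique continuation for all time as a viscosity solution. We show that if the deformed Hermitian--Yang--Mills equation has a solution, of any phase, then the flow becomes smooth after a finite time and converges to it exponentially. On K\"ahler surfaces we find the limit in every cohomology class, stable or not: the flow converges to the canonical singular solution as a current, and smoothly away from finitely many curves of negative self-intersection. We also show that it is necessary to pass through singularities. Outside the hypercritical range, the smooth flow can blow up in finite time even if its initial phase is arbitrarily close to a constant.
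\end{abstract}
\maketitle

%==============Section 1==========================
\section{Introduction}
Let $X$ be a compact connected complex manifold of dimension $n$, let $\a$ be a K\"ahler form and $\hat{F}$ a closed real $(1,1)$-form on $X$, and write $F_\phi:=\hat{F}+\dd \phi$. If $\lambda_1,\ldots,\lambda_n$ are the eigenvalues of $F_\phi$ with respect to $\a$, the {\it Lagrangian phase} of $\phi$ is
\[
\Theta_\a(\phi):=\sum_{i=1}^n \arctan \lambda_i.
\]
The {\it deformed Hermitian--Yang--Mills (dHYM) equation} asks for a smooth function $\psi$ and a constant $\theta$ with
\begin{equation} \label{dHYM}
\Theta_\a(\psi)=\theta,
\end{equation}
so that $\Im \big(e^{-\sqrt{-1}\theta}(\a+\sqrt{-1}F_\psi)^n\big)=0$. It is mirror to the special Lagrangian equation \cite{LYZ00}. The mirror of the Lagrangian mean curvature flow is the {\it line bundle mean curvature flow} (LBMCF) of Jacob--Yau \cite{JY17}:
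\begin{equation} \label{LBMCF}
\p_t \phi=\Theta_\a(\phi).
\end{equation}
One usually subtracts a constant from the right hand side, which does not affect $F_{\phi_t}$. On the symplectic side, Thomas--Yau \cite{TY02} predicted that the flow of a stable Lagrangian with small phase variation stays smooth and converges to a special Lagrangian. Joyce \cite{Joy15} proposed that in general one should continue the flow through its singularities and read off the stability from the limit. The corresponding problem for line bundles is to decide whether \eqref{LBMCF} finds the solution to \eqref{dHYM} when there is one, and what it finds when there is none.

The known answers concern special initial data. If $\phi_0$ is {\it hypercritical}, that is $\Theta_\a(\phi_0)>(n-1)\frac{\pi}{2}$, then the operator is concave along the flow. In this case the flow exists for all time \cite{JY17,Tak21}, and it converges under a curvature assumption on $\a$ \cite{JY17} or a subsolution assumption \cite{CJY20}. For hypercritical data on surfaces, Takahashi \cite{Tak21} treated classes on the boundary of the solvable region under a semipositivity condition, and proved convergence away from finitely many curves. Han--Jin \cite{HJ20} proved convergence for data which are $C^2$-close to a solution. On the other hand, Chan--Jacob \cite{CJ25} found that finite time singularities occur, even in classes where \eqref{dHYM} is solvable. The lack of concavity has led to the study of other flows \cite{Tak20,FYZ24}, which are defined only in a restricted range of phases.

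In this paper we study the flow \eqref{LBMCF} itself, for arbitrary initial data. For every $\phi_0 \in C^0(X;\R)$ it has a unique continuous viscosity solution on $X \times [0,\infty)$, which agrees with the classical solution as long as the latter exists (Theorem \ref{ltime}). We call it the {\it weak LBMCF}. Our first main theorem has no assumption on the dimension, the curvature, the phase or the initial data.

\begin{thm} \label{conv}
Let $X$ be a compact connected complex manifold with a K\"ahler form $\a$ and a closed real $(1,1)$-form $\hat{F}$. Assume that \eqref{dHYM} has a smooth solution $(\psi,\theta)$. Then for every $\phi_0 \in C^0(X;\R)$ the weak LBMCF is smooth on $X \times [t_*,\infty)$, where $t_*=C(1+\osc_X(\phi_0-\psi))$, and there is $c \in \R$ such that
\[
\|\phi_t-\theta t-\psi-c\|_{C^k(X)} \leq C_k e^{-\nu(t-t_*)}, \qquad t \geq t_*, \quad k \geq 0.
\]
The constants $C,\nu>0$ depend only on $\a$ and $F_\psi$, and $C_k$ depends in addition on $k$.
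\end{thm}

\begin{cor} \label{equiv}
The following are equivalent.
\begin{enumerate}
\item The dHYM equation has a smooth solution.
\item For some $\phi_0$, the weak LBMCF is smooth for large $t$ and $F_{\phi_t}$ converges in $C^\infty(X)$.
\item The same holds for every $\phi_0 \in C^0(X;\R)$.
\end{enumerate}
\end{cor}

For supercritical phases $\theta>(n-2)\frac{\pi}{2}$, solvability is characterized by numerical stability \cite{Che21,CLT24}. So in this range stability implies the convergence of the flow from all initial data.

Next we let $n=2$ and drop the solvability assumption. If $[\a] \cdot [\hat{F}]=0$, then \eqref{dHYM} with $\theta=0$ is the linear equation $\a \wedge F_\psi=0$, and Theorem \ref{conv} applies. Using the symmetry $(\hat{F},\phi) \mapsto (-\hat{F},-\phi)$, we may therefore assume $[\a] \cdot [\hat{F}]>0$. Datar--Mete--Song \cite{DMS23} attached to such a class the following canonical singular solution. Take $\theta \in (0,\pi)$ with
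\begin{equation} \label{deftheta}
\vol \big( \cot \theta [\a]+[\hat{F}] \big)=(1+\cot^2 \theta)[\a]^2,
\end{equation}
and let $\cot \theta [\a]+[\hat{F}]=P+[N]$ be the Zariski decomposition. The curves $C_i$ with $P \cdot [C_i]=0$ are finite in number and have negative self-intersection. By \cite{BEGZ10} there is a unique closed positive current $T \in P$ whose non-pluripolar square is $(1+\cot^2 \theta)\a^2$. Identifying a divisor with its current of integration, we set
\begin{equation} \label{defFinfty}
F_\infty=\hat{F}+\dd \psi:=T-\cot \theta \, \a+N.
\end{equation}
Then $\psi$ is smooth and solves \eqref{dHYM} on $X \backslash \bigcup_i C_i$. Our second main theorem is the following.

\begin{thm} \label{surf}
Let $X$ be a compact connected complex surface with a K\"ahler form $\a$ and a closed real $(1,1)$-form $\hat{F}$ such that $[\a] \cdot [\hat{F}]>0$. Let $\phi_t$ be the weak LBMCF starting from any $\phi_0 \in C^0(X;\R)$. Then there are constants $c(t)$ with the following properties.
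\begin{enumerate}
\item $\phi_t-c(t) \to \psi$ in $L^1(X)$ as $t \to \infty$. In particular $F_{\phi_t} \to F_\infty$ as currents.
\item For every compact set $K \subset X \backslash \bigcup_i C_i$, the flow is smooth near $K$ for all large $t$, and $\phi_t-c(t) \to \psi$ and $\Theta_\a(\phi_t) \to \theta$ in $C^\infty(K)$.
\end{enumerate}
\end{thm}

Let $\hat{\Theta} \in (0,\pi)$ be the argument of $\int_X(\a+\sqrt{-1}\hat{F})^2$. If $\cot \hat{\Theta}[\a]+[\hat{F}]$ is nef, then $\theta=\hat{\Theta}$ and $N=0$. Otherwise $\theta>\hat{\Theta}$ and $N \neq 0$, so the curvature concentrates along the destabilizing divisor $N$. The theorem of \cite{Tak21}, which was modelled on \cite{FLSW14}, concerns the case where $\cot \hat{\Theta} \a+\hat{F} \geq 0$, $\hat{\Theta}>\frac{\pi}{2}$ and $\phi_0$ is hypercritical. There one can moreover take $c(t)=\hat{\Theta}t+\mathrm{const}$. For the concave flow of \cite{FYZ24}, the boundary case on surfaces is treated in \cite{FYZ24,Mur24}, and unstable examples with Calabi symmetry in \cite{DMS23}. Recently Liu \cite{Liu26} proved the convergence of the $J$-flow, which is also concave, in unstable classes of any dimension. We do not treat unstable classes for \eqref{LBMCF} when $n \geq 3$.

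One may hope that weak solutions are unnecessary when the initial phase is nearly constant, or at least supercritical. The latter is true on the blowup of $\mathbb{P}^n$, $n \geq 3$, under Calabi symmetry \cite{CJ25}. Both hopes fail in general, and the hypercritical threshold for smooth long time existence is sharp.

\begin{thm} \label{sing}
Let $n \geq 2$, $X=\C^n/(\Z^n+\sqrt{-1}\Z^n)$, $\a=\frac{\sqrt{-1}}{4}\sum_j dz_j \wedge d\bar{z}_j$ and $\hat{F}=a\a$, so that $\psi=0$ solves \eqref{dHYM} with $\theta=n \arctan a$. Assume $|\theta| \leq (n-1)\frac{\pi}{2}$. Then for every $\e>0$ there is $\phi_0 \in C^\infty(X;\R)$ with $\|\phi_0\|_{C^1}<\e$ and $|\Theta_\a(\phi_0)-\theta|<\e$ such that \eqref{LBMCF} has no smooth solution on $X \times [0,\e]$ starting from $\phi_0$.
\end{thm}

By Theorem \ref{sing} there is no a priori $C^2$-estimate along the flow, and the Evans--Krylov theory is not available either. We use instead only the ellipticity of the operator near the limit $\psi$. The first step is a strong maximum principle in measure, proved by sliding paraboloids as in Savin \cite{Sav07}. It shows that $\phi_t-\psi$ cannot stay close to both its upper and its lower bound, and it needs no equicontinuity in space. (For the use of strong maximum principles in large time problems, see for instance \cite{BS01}.) Once the oscillation is small, the theorem of Y.~Wang \cite{Wan13} gives smoothness. For Theorem \ref{surf} we must also keep the extrema from staying near the curves $C_i$. We construct upper and lower barriers whose gain in phase near the curves is at least twice their loss elsewhere. This condition is modelled on the drift conditions for Markov chains \cite{MT93}, and we derive it from the orthogonality $P \cdot [C_i]=0$.

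The paper is organized as follows. Section \ref{backnot} collects notation and the facts on viscosity solutions that we need. In Section \ref{ltimef} we construct the weak LBMCF, and in Section \ref{examples} we prove Theorem \ref{sing}. In Section \ref{convflow} we prove Theorem \ref{conv} and Corollary \ref{equiv}, together with a criterion for convergence to a singular solution in any dimension. In Section \ref{surfaces} we verify this criterion on surfaces and prove Theorem \ref{surf}.

%==============Section 2==========================
\section{Background and notation} \label{backnot}
\subsection{Formulas}
For a real $(1,1)$-form $F$ at a point, with eigenvalues $\lambda_i$ with respect to $\a$, we also write $\Theta_\a(F)=\sum_i \arctan \lambda_i$. This is a smooth increasing function of $F$ with $|\Theta_\a|<n\frac{\pi}{2}$. By the min-max principle it is Lipschitz in $F$, with constant $n$ for the operator norm. Its linearization at $F$ is the elliptic operator
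\[
\Delta_\eta f=\eta^{i\bar{j}}\p_i \p_{\bar{j}} f, \qquad \eta_{i\bar{j}}=\a_{i\bar{j}}+F_{i\bar{\ell}}\a^{k\bar{\ell}}F_{k\bar{j}}.
\]
The dependence on the base point is uniform in the following sense.

\begin{lem} \label{unifx}
On a compact coordinate ball there is $C>0$ such that
\[
\big|\Theta_{\a(z)}(\hat{F}(z)+H)-\Theta_{\a(z')}(\hat{F}(z')+H)\big| \leq C|z-z'|
\]
for all $z,z'$ and all real $(1,1)$-forms $H$ with constant coefficients.
\end{lem}
\begin{proof}
The change in $\hat{F}$ is handled by the Lipschitz property. If $e^{-\d}\a(z) \leq \a(z') \leq e^{\d}\a(z)$, then by the min-max principle the ordered eigenvalues of a fixed form with respect to $\a(z)$ and $\a(z')$ satisfy $\lambda_i'=e^{\d_i}\lambda_i$ with $|\d_i| \leq \d$. It remains to note that $|\frac{d}{ds}\arctan(e^s\lambda)| \leq \frac{1}{2}$ for all $s,\lambda \in \R$.
\end{proof}

\subsection{Viscosity solutions} \label{visc}
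Our reference is \cite{CIL92}. An upper semicontinuous function $u$ on an open subset of $X \times \R$ is a {\it subsolution} to \eqref{LBMCF} if $\p_t f \leq \Theta_\a(f)$ at every local maximum of $u-f$, for every smooth $f$. {\it Supersolutions} are defined symmetrically, and a {\it solution} is a continuous function which is both. Inequalities such as $\Theta_\a(u) \geq h$ for non-smooth functions on $X$ are understood in the same way. If a function takes infinite values, it is tested only where it is finite.

We use two standard facts. First, the upper relaxed limit of subsolutions of locally uniformly converging equations is a subsolution of the limit equation, and similarly for the lower relaxed limit of supersolutions \cite[Section 6]{CIL92}. Second, if $\omega$ is a smooth closed real $(1,1)$-form, an upper semicontinuous function $u \not\equiv -\infty$ with $\omega+\dd u \geq 0$ in the viscosity sense is $\omega$-PSH \cite[Proposition 1.3]{EGZ11}.

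Suppose that $\psi$ is smooth and $\Theta_\a(\psi)=\theta$ on an open set $U \subset X$. From now on $\Delta_\eta$ denotes the linearization at $F_\psi$. For $x \in U$ we put
\begin{equation} \label{defG}
G^\pm(x,H):=\pm \big( \Theta_\a(F_\psi(x) \pm H)-\theta \big).
\end{equation}
Both operators are smooth, increasing in $H$ and zero at $H=0$, and both have the linearization $\Delta_\eta$ there. If $\phi$ solves \eqref{LBMCF}, then $w=\pm(\phi-\psi-\theta t)+\mathrm{const}$ solves $\p_t w=G^\pm(x,\dd w)$. The following is \cite[Theorem 1.1]{Wan13}, the parabolic version of \cite{Sav07}, applied to $G^+$.

\begin{thm}[Y.~Wang] \label{small}
Let $B_1 \Subset U$ be a coordinate ball. There are $d,C>0$ such that every viscosity solution to $\p_t w=G^+(x,\dd w)$ on $B_1 \times (-1,0]$ with $|w| \leq d$ is of parabolic class $C^{2,1/2}$ on $B_{1/2} \times (-\frac{1}{4},0]$, with norm at most $C$.
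\end{thm}
By the Schauder theory, such a solution is smooth, with uniform bounds for all derivatives on smaller cylinders.

\subsection{The case $n=2$}
Let $v:=\sqrt{(1+\lambda_1^2)(1+\lambda_2^2)} \geq 1$. Since $1-\lambda_1\lambda_2=v\cos\Theta_\a$ and $\lambda_1+\lambda_2=v\sin\Theta_\a$, for $\tau \in (0,\pi)$ we have
\begin{equation} \label{MAid}
(\cot\tau \, \a+F)^2-(1+\cot^2\tau)\a^2=\frac{v\sin(\Theta_\a(F)-\tau)}{\sin\tau}\a^2.
\end{equation}
If $\Theta_\a(F) \geq \tau$, then $\arctan\lambda_i>\tau-\frac{\pi}{2}$, that is $\lambda_i>-\cot\tau$. Conversely, if $\lambda_i>-\cot\tau$ for both $i$, then $|\Theta_\a(F)-\tau|<\pi$. Hence
\begin{equation} \label{Gamma}
\Gamma_\tau:=\{F \mid \Theta_\a(F) \geq \tau\}=\big\{F \mid \cot\tau \, \a+F>0, \ (\cot\tau \, \a+F)^2 \geq (1+\cot^2\tau)\a^2 \big\}.
\end{equation}
In particular $\Gamma_\tau$ is convex, and a function $u \not\equiv -\infty$ with $\Theta_\a(u) \geq \tau$ in the viscosity sense is $(\cot\tau \, \a+\hat{F})$-PSH.

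\begin{lem} \label{shift}
For $\theta \in (0,\pi)$ there is $c_0 \in (0,\frac{\theta}{2})$ such that for $0 \leq s \leq c_0$:
\begin{enumerate}
\item if $\Theta_\a(F) \geq \theta-c_0 s$, then $\Theta_\a(F+s\a) \geq \theta+c_0 s$;
\item $\cot(\theta-s)-\cot\theta \leq s/c_0$.
\end{enumerate}
\end{lem}
\begin{proof}
If the phase of a form lies in $I:=[\frac{\theta}{2},\frac{\theta+\pi}{2}]$, then its smaller eigenvalue satisfies $\frac{\theta-\pi}{2}<\arctan\lambda_2 \leq \frac{\theta+\pi}{4}$. So for small $c_0$ we have $\frac{d}{ds}\Theta_\a(F+s\a) \geq 2c_0$ whenever $\Theta_\a(F+s\a) \in I$. This gives (1) as soon as $\theta \pm c_0^2 \in I$. Property (2) holds after decreasing $c_0$.
\end{proof}

%==============Section 3==========================
\section{Long time existence} \label{ltimef}
\begin{thm} \label{ltime}
For every $\phi_0 \in C^0(X;\R)$ there is a unique $\phi \in C^0(X \times [0,\infty))$ with initial value $\phi_0$ which solves \eqref{LBMCF} in the viscosity sense for $t>0$. Moreover:
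\begin{enumerate}
\item For two solutions $\phi,\phi'$, the function $\max_X(\phi_t-\phi_t')$ is non-increasing.
\item $|\phi_t-\phi_{t'}| \leq n\frac{\pi}{2}|t-t'|$.
\item If $\phi_0$ is smooth and $\Theta_\a(\phi_0) \geq \theta_0$, then $\Theta_\a(\phi_t) \geq \theta_0$ in the viscosity sense for every $t>0$.
\end{enumerate}
\end{thm}
The proof rests on the following comparison lemma.

\begin{lem} \label{comp}
Let $u$ be upper and $u'$ lower semicontinuous, both real valued.
\begin{enumerate}
\item Suppose that $u$ is a subsolution and $u'$ a supersolution to \eqref{LBMCF} near $(x_0,t_0)$. If $g \in C^\infty(\R)$ and $u-u'-g(t)$ has a local maximum at $(x_0,t_0)$, then $\frac{dg}{dt}(t_0) \leq 0$.
\item Let $h \in C^0(X)$ and $\d>0$. If $\Theta_\a(u) \geq h+\d u$ and $\Theta_\a(u') \leq h+\d u'$ on $X$, then $u \leq u'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Use coordinates $p=(z,t)$ near $p_0=(x_0,t_0)$, with $z$ holomorphic. Let $(p_k,p_k')$ maximize
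\[
u(p)-g(t)-|p-p_0|^4-u'(p')-k|p-p'|^2
\]
over pairs of points in a small closed ball around $p_0$. Then $p_k,p_k' \to p_0$. By \cite[Theorem 3.2]{CIL92}, the function $u-g-|p-p_0|^4$ has a limiting superjet at $p_k$, and $u'$ has a limiting subjet at $p_k'$, with the same first order part and with ordered second order parts. Let $b_k$ be the common time derivative, and let $H_k \leq H_k'$ be the $(1,1)$-parts of the spatial Hessians. Then
\[
b_k+\tfrac{dg}{dt}(t_0) \leq \Theta_{\a(z_k)}(\hat{F}(z_k)+H_k)+o(1), \qquad b_k \geq \Theta_{\a(z_k')}(\hat{F}(z_k')+H_k').
\]
Subtracting, and using monotonicity and Lemma \ref{unifx}, we get $\frac{dg}{dt}(t_0) \leq 0$.

(2) The same argument without the variable $t$, at a maximum point $x_0$ of $u-u'$, gives $\d(u-u')(x_0) \leq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ltime}]
Lemma \ref{comp} (1) with $g=\e/(t_1-t)$ shows that a bounded subsolution and a bounded supersolution on $X \times [0,t_1)$ which are ordered at $t=0$ remain ordered. This gives uniqueness and (1). Since $|\Theta_\a|<n\frac{\pi}{2}$, the continuous functions $\phi_0-n\frac{\pi}{2}t$ and $\phi_0+n\frac{\pi}{2}t$ are a subsolution and a supersolution. Perron's method \cite[Section 4]{CIL92} produces a solution between them. Applying (1) to $\phi_t$ and $\phi_{t+s}$, we get (2).

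In the situation of (3), the function $\phi_0+\theta_0 t$ is a subsolution. Hence $\phi_s \geq \phi_0+\theta_0 s$, and $\phi_{t+s} \geq \phi_t+\theta_0 s$ by (1). Suppose that $\phi_{t_0}-f$ has a strict local maximum at $x_0$. Then $\phi-f-k(t-t_0)^2$ has local maxima at points $(x_k,t_k) \to (x_0,t_0)$, and there $\theta_0 \leq 2k(t_k-t_0) \leq \Theta_\a(f)(x_k)$. Letting $k \to \infty$ proves (3).
\end{proof}

In the same way, Lemma \ref{comp} (2) and Perron's method with constant barriers give the following.

\begin{lem} \label{discount}
For $h \in C^0(X)$ and $\d>0$, the equation $\Theta_\a(u)=h+\d u$ has a unique viscosity solution $u \in C^0(X)$.
\end{lem}

%==============Section 4==========================
\section{Examples: finite time singularities on abelian varieties} \label{examples}
In this section we prove Theorem \ref{sing}. By symmetry we may assume $a \geq 0$. For a real symmetric matrix $S$, let $\Theta(S)$ be the sum of the arctangents of its eigenvalues. If $\phi$ depends only on $x=\Re \, z$ and $u:=\frac{a}{2}|x|^2+\phi$, then \eqref{LBMCF} reads $\p_t u=\Theta(D^2u)$. Differentiating this equation, we see that the graph of $Du$ moves by mean curvature in the flat manifold
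\[
M:=\R^{2n}/\Z^n, \qquad k \cdot (x,y)=(x+k,y+ak).
\]
We construct a limit of such graphs which is smooth, has a vertical tangent, and overturns immediately under the mean curvature flow. As in the elliptic examples of \cite{MS24}, we describe it through a Legendre transform, here in one variable only.

\subsection{The local model}
Write $\xi=(p,x')=(p,x_2,\ldots,x_n)$. There are $b>0$ and $g \in C_c^\infty(\R^n)$ with
\[
g_{pp} \leq 1 \ \text{ on } \R^n, \qquad g=\mathrm{const}+\tfrac{1}{2}p^2+bpx_2^2 \ \text{ near } 0.
\]
Indeed, take an even function in $C_c^\infty(\R)$ which is at most $1$, equals $1$ near $0$ and has integral zero. It is the second derivative of an even function $g_0 \in C_c^\infty(\R)$. Let $g_1$ be the product of $g_0(p)$ with a cutoff function in $x'$, and let $g_2 \in C_c^\infty(\R^n)$ be equal to $px_2^2$ near $\supp g_1$. Then $g=g_1+bg_2$ works for small $b$.

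Since $0 \leq \theta \leq (n-1)\frac{\pi}{2}$, we can choose $a_2,\ldots,a_n \in \R$ such that
\[
a_2<0, \qquad \bigg|\frac{\pi}{2}+\sum_{j \geq 2}\arctan a_j-\theta\bigg|<\frac{\e}{4}.
\]
For $\kappa>0$ and $\d \in [0,1]$ we put
\[
w_\d(\xi):=\frac{1}{2}\sum_{j \geq 2}a_jx_j^2+\kappa\Big((1-\d)g-\frac{1}{2}p^2\Big),
\]
and we let $L_\d \subset \R^{2n}$ be the submanifold parametrized by
\[
x=(-\p_p w_\d,x'), \qquad y=(p,\p_{x'}w_\d).
\]
The unitary rotation $(x_1,y_1) \mapsto (y_1,-x_1)$ maps $L_\d$ to the graph of $Dw_\d$. So $L_\d$ is a smooth family for $\d \in [0,1]$, including $\d=0$.

If $\d>0$, then $\p_p^2w_\d \leq -\kappa\d$, and $\xi \mapsto x$ is a diffeomorphism of $\R^n$. Thus $L_\d$ is the graph of $Du_\d$, where $u_\d(x):=w_\d+px_1$. Outside a compact subset of a ball $B_R$, both independent of $\d$, we have $u_\d=\frac{1}{2}\langle A_0x,x\rangle$ with $A_0:=\diag(\kappa^{-1},a_2,\ldots,a_n)$. Moreover
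\[
\Theta(D^2u_\d)(x)=\frac{\pi}{2}+\Theta(D^2w_\d)(\xi).
\]
Indeed, this holds modulo $\pi$ because the rotation shifts the Lagrangian angle by $\frac{\pi}{2}$, and it holds exactly outside a compact set. We fix $\kappa$ so small that $|\Theta(D^2u_\d)-\theta|<\frac{\e}{2}$ for all $\d \in (0,1]$.

\subsection{Gluing}
By interpolating the arctangents of the entries, we find a smooth path of diagonal matrices $A(s)$ with $A(s)=A_0$ for $s \leq 0$, $A(s)=aI$ for $s \geq 1$, and $|\Theta(A(s))-\theta|<\frac{\e}{2}$. For $\nu>0$, the function
\[
q(x):=\tfrac{1}{2}\big\langle A\big(\nu\log(|x|/R)\big)x,x\big\rangle
\]
has Hessian $A(\nu\log(|x|/R))+O(\nu)$. We replace $u_\d$ by $q$ outside $B_R$ and modify $L_\d$ accordingly. For small $\nu$ we have $|\Theta(D^2u_\d)-\theta|<\e$ everywhere, and $u_\d-\frac{a}{2}|x|^2$ has compact support. After a rescaling $u_\d(x) \mapsto r^2u_\d(x/r)$ with $r$ independent of $\d$, this difference is supported in $B_{1/4}$ and has $C^1$-norm less than $\e$. Let $\phi_{0,\d}$ be its periodic extension. The $L_\d$, $\d \in [0,1]$, become a smooth family of compact submanifolds of $M$.

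\subsection{Overturning}
Let $L_{\d,t}$ be the mean curvature flow of $L_\d$. It exists for a short time independent of $\d$, and it depends continuously on $\d$ in the smooth topology. We orient it continuously so that $dp \wedge dx_2 \wedge \cdots \wedge dx_n>0$ near $\xi=0$ at $t=0$. The rescaling does not affect the signs computed below, so we ignore it.

Near $\xi=0$ and for small $t$, the rotated $L_{0,t}$ is the graph of a map $f(\xi,t)=(f^1,\ldots,f^n)$, where $x_1=-f^1$ and $f(\cdot,0)=Dw_0$. It satisfies $\p_tf=\eta^{ij}\p_i\p_jf$, where $\eta$ is the induced metric. At $t=0$ we have $\eta=I+(D^2w_0)^2$, and hence $\p_tf=D(\Theta(D^2w_0))$. Near the origin on the line $x'=0$,
\[
D^2w_0=\diag(0,a_2+2\kappa bp,a_3,\ldots,a_n).
\]
Therefore $\p_pf^1(0,0)=0$ and
\[
\p_t\p_pf^1(0,0)=\frac{d^2}{dp^2}\arctan(a_2+2\kappa bp)\Big|_{p=0}=-\frac{8\kappa^2b^2a_2}{(1+a_2^2)^2}>0.
\]
It follows that for some $t_1 \in (0,\e)$ the form
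\[
dx_1 \wedge \cdots \wedge dx_n=-\p_pf^1 \, dp \wedge dx_2 \wedge \cdots \wedge dx_n
\]
is negative somewhere on $L_{0,t_1}$. The same is then true on $L_{\d,t_1}$ for some $\d>0$.

Suppose that \eqref{LBMCF} has a smooth solution on $[0,t_1]$ starting from $\phi_{0,\d}$. By uniqueness it depends only on $x$. By the uniqueness of the mean curvature flow, $L_{\d,t}$ is then the graph of a smooth map for all $t \in [0,t_1]$. So $dx_1 \wedge \cdots \wedge dx_n$ never vanishes on $L_{\d,t}$. It is positive at $t=0$, hence also at $t=t_1$. This contradiction proves Theorem \ref{sing}. \qed

%==============Section 5==========================
\section{Convergence of the flow} \label{convflow}
In this section $n$ is arbitrary, $U \subset X$ is a connected open set, and $\psi \in C^\infty(U)$ satisfies $\Theta_\a(\psi)=\theta$.

\subsection{A strong maximum principle in measure}
\begin{lem} \label{smp}
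Let $G$ be one of the operators $G^\pm$ in \eqref{defG}. Let $w_j$ be continuous supersolutions to $\p_tw=G(x,\dd w)$ on $U \times (-2,1)$, which are Lipschitz in $t$ with a constant $L$ independent of $j$. Suppose that
\begin{enumerate}
\item $\liminf_{j}\inf_{K \times (-2,1)}w_j \geq 0$ for every compact $K \subset U$;
\item $w_j(x_j,0) \to 0$ for a sequence $x_j$ in a compact subset of $U$.
\end{enumerate}
Then $w_j(\cdot,-1) \to 0$ in measure on compact subsets of $U$.
\end{lem}
\begin{proof}
{\it Step 1. We have $\inf_Vw_j \to 0$ for every non-empty open set $V \Subset U \times (-2,0)$.}

Otherwise, along a subsequence, $w_j \geq c>0$ on $V$ and $x_j \to x_\infty \in U$. The lower relaxed limit $w$ of this subsequence is a lower semicontinuous supersolution with values in $[0,\infty]$. It is positive on $V$, and $w(x_\infty,0)=0$. We claim that if $x',x''$ lie in a coordinate ball in $U$ and $t'<t''$, then $w(x',t')>0$ implies $w(x'',t'')>0$. Since $U$ is connected, this gives a contradiction.

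Let $\g(t)$ be the affine path with $\g(t')=x'$ and $\g(t'')=x''$, and let $\bar{t}$ be slightly larger than $t''$. Choose $r>0$ so small that $w(\cdot,t')$ has a positive lower bound on $\bar{B}_r(x')$ and the tube $\{|z-\g(t)| \leq r, \ t' \leq t \leq \bar{t}\}$ lies over the coordinate ball. On this tube put $q:=r^2-|z-\g(t)|^2$ and $b:=e^{-\Lambda t}q^2$. Then, with $c,C>0$ independent of $\Lambda$,
\[
(\p_t-\Delta_\eta)b \leq e^{-\Lambda t}\big(-\Lambda q^2+Cq-c(r^2-q)\big)<0
\]
for large $\Lambda$. Since $G(x,\e\dd b)=\e\Delta_\eta b+O(\e^2)$, for small $\e$ the function $\e b$ is a smooth strict subsolution which lies below $w$ on the parabolic boundary of the tube. By the definition of a supersolution, $w-\e b+\e'/(\bar{t}-t)$ cannot have a negative minimum for any $\e'>0$. So $w(x'',t'') \geq \e b(x'',t'')>0$, as claimed.

\smallskip
{\it Step 2. Almost all points are contact points.}

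Fix $x_0 \in U$ and $\e \in (0,1)$. Choose holomorphic coordinates centered at $x_0$ in which $\Delta_\eta$ is the Euclidean Laplacian at $x_0$. We regard $G$ as a function of the real Hessian $S$. For all sufficiently small $r,\kappa>0$ we have
\begin{equation} \label{trace}
y \in B_{2r}, \quad S \geq -\kappa I, \quad G(y,S) \leq \e\kappa \quad \Longrightarrow \quad \tr S \leq 2\e\kappa.
\end{equation}
Indeed, if $\tr S>2\e\kappa$, there is $S'$ with $-\kappa I \leq S' \leq S$ and $\tr S'=2\e\kappa$. Then $\|S'\| \leq (2n+2)\kappa$, and
\[
G(y,S) \geq G(y,S') \geq 2\e\kappa-C(r+\kappa)\kappa>\e\kappa.
\]

Fix such $r$ and $\kappa$. Given $h>0$, choose $\tau \in (0,\frac{1}{2})$ with $L\tau \leq \frac{h}{4}$, and define the semiconcave function
\begin{equation} \label{infconv}
W_j(x):=\min\big\{w_j(y,t)+\e\kappa(t+1)^2+k_j|x-y|^2 \ \big| \ y \in \bar{B}_{2r}, \ |t+1| \leq \tau\big\}.
\end{equation}
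As $w_j$ is continuous, we can take $k_j$ so large that for $x \in \bar{B}_r$ every minimizing $y$ lies in $B_{2r}$, and
\begin{equation} \label{wW}
w_j(x,-1) \leq W_j(x)+\tfrac{h}{2}.
\end{equation}
Let $\Sigma_j$ be the compact set of points at which $W_j+\frac{\kappa}{2}|\cdot-a|^2$ attains its minimum over $\bar{B}_r$, for some $a \in \bar{B}_{(1-\e)r}$. By Step 1 and assumption (1), these minimum values tend to zero. They do so uniformly in $a$, because they are equi-Lipschitz in $a$. Using (1) again, we see that each term of the minimized sum tends to zero. So for large $j$ we have $\Sigma_j \subset B_r$ and $W_j<\frac{h}{2}$ on $\Sigma_j$, and for $x \in \Sigma_j$ every minimizer $(y,t)$ in \eqref{infconv} satisfies $|t+1|<\tau$.

Let $x \in \Sigma_j$ be a point where $W_j$ is twice differentiable, and let $S:=D^2W_j(x)$. Then $S \geq -\kappa I$. For $(x',t')$ near $(x,t)$ we have
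\[
w_j(y+x'-x,t') \geq W_j(x')-\e\kappa(t'+1)^2-k_j|x-y|^2,
\]
with equality at $(x,t)$. Since $w_j$ is a supersolution, $G(y,S) \leq -2\e\kappa(t+1) \leq \e\kappa$. By \eqref{trace} and the inequality of arithmetic and geometric means,
\[
0 \leq \det(I+\kappa^{-1}S) \leq \Big(1+\frac{\e}{n}\Big)^{2n} \leq e^{2\e}.
\]
On $\Sigma_j$ the function $W_j$ is touched from both sides by paraboloids of fixed opening. Hence $x \mapsto a=x+\kappa^{-1}DW_j(x)$ is a Lipschitz map from $\Sigma_j$ onto $\bar{B}_{(1-\e)r}$. Alexandrov's theorem and the area formula give $|\Sigma_j| \geq e^{-2\e}(1-\e)^{2n}|B_r|$. By \eqref{wW} we conclude that
\[
\limsup_{j \to \infty}\frac{|\{w_j(\cdot,-1) \geq h\} \cap B_r|}{|B_r|} \leq 1-e^{-2\e}(1-\e)^{2n}
\]
for all sufficiently small $r$.

Since $x_0$ and $\e$ are arbitrary, any weak-$*$ limit of the indicator functions of the sets $\{w_j(\cdot,-1) \geq h\}$ has density zero at every point of $U$. So it vanishes by the Lebesgue differentiation theorem. Together with (1), this proves the lemma.
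\end{proof}

\begin{lem} \label{dich}
For every compact $K \subset U$ and $d>0$, there are a compact set $K'$ with $K \subset K' \subset U$ and a number $\g>0$ with the following property. Let $\phi$ be a weak LBMCF, $w:=\phi-\psi-\theta t$ and $t_0 \geq 2$. If
\[
a \leq w \leq b \ \text{ on } K' \times [t_0-2,t_0+1], \qquad b-a \geq d,
\]
then either $w(\cdot,t_0) \geq a+\g$ on $K$, or $w(\cdot,t_0) \leq b-\g$ on $K$.
\end{lem}
\begin{proof}
Otherwise we have counterexamples $w_j,a_j,b_j$ for an exhaustion $K_j'$ of $U$ and $\g_j=1/j$. Translate the time so that $t_0=0$. By Theorem \ref{ltime} (2), Lemma \ref{smp} applies to $w_j-a_j$ with $G^+$, and to $b_j-w_j$ with $G^-$. So both tend to zero in measure at time $-1$. This is impossible, since their sum is at least $d$.
\end{proof}

\subsection{Proof of Theorem \ref{conv} and Corollary \ref{equiv}}
\begin{proof}[Proof of Theorem \ref{conv}]
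Put $w:=\phi-\psi-\theta t$. By Theorem \ref{ltime} (1), $\max_Xw_t$ is non-increasing and $\min_Xw_t$ is non-decreasing. Cover $X$ by finitely many balls $B_{1/4}$, each in a coordinate ball $B_1$, and let $d$ be the least of the constants given by Theorem \ref{small}. Lemma \ref{dich} with $U=K=X$ shows that
\[
\osc_Xw_t \geq d \quad \Longrightarrow \quad \osc_Xw_{t+2} \leq \osc_Xw_t-\g.
\]
Hence for $t \geq t_1:=2+2\g^{-1}\osc_Xw_0$ the function $w$ takes values in a fixed interval of length $d$. By Theorem \ref{small}, it is smooth for $t \geq t_1+1$, with uniform bounds for all derivatives.

For these times $w$ solves the linear equation $\p_tw=a^{i\bar{j}}\p_i\p_{\bar{j}}w$, where $a^{i\bar{j}}$ is the average of $\eta^{i\bar{j}}$ over the segment from $F_\psi$ to $F_{\phi_t}$. This equation is uniformly parabolic, and its coefficients have uniformly bounded derivatives. The Harnack inequality \cite{KS80} gives $\osc_Xw_{t+1} \leq e^{-\nu}\osc_Xw_t$ for a uniform $\nu>0$. So $w_t$ converges exponentially to a constant $c$, and the Schauder estimates give the same rate in $C^k$.
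\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
By Theorem \ref{conv}, it remains to show that (2) implies (1). Let $F$ be the limit of $F_{\phi_t}$. Then $\p_t\phi \to \Theta_\a(F)$ uniformly, so $\phi_t/t \to \Theta_\a(F)$. Since $\dd\phi_t$ is bounded, so is $\osc_X\phi_t$. Hence $\Theta_\a(F)$ is constant.
\end{proof}

\subsection{A criterion for convergence to a singular solution}
If $U \neq X$, the extrema of $\phi_t-\psi$ may escape to $X \backslash U$. The following barriers prevent this.

\begin{prop} \label{criterion}
Suppose that there are a compact set $K \subset U$, positive numbers $\s_k \to 0$, and functions $\psi_k^+ \in C^0(X)$ and $\psi_k^- \in C^\infty(U)$ such that:
\begin{enumerate}
\item $\psi_k^\pm \to \psi$ locally uniformly on $U$, and each $\psi_k^-$ tends to $-\infty$ along $\p U$;
\item $\Theta_\a(\psi_k^+) \leq \theta+\s_k$ on $X$, and $\Theta_\a(\psi_k^+) \leq \theta-2\s_k$ on $X \backslash K$;
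\item $\Theta_\a(\psi_k^-) \geq \theta-\s_k$ on $U$, and $\Theta_\a(\psi_k^-) \geq \theta+2\s_k$ on $U \backslash K$.
\end{enumerate}
Then for every weak LBMCF $\phi$ and every compact $K_1 \subset U$, the function $w:=\phi-\psi-\theta t$ satisfies
\[
\lim_{t \to \infty}\ \osc_{K_1 \times [t-1,t]}w=0.
\]
\end{prop}
\begin{proof}
Fix $d>0$ and take $K',\g$ from Lemma \ref{dich}. We may assume $K_1 \subset K'$. Fix $k$ so large that
\[
\s:=\s_k, \qquad \d:=\max_{\pm}\sup_{K'}|\psi_k^\pm-\psi|
\]
are both less than $\frac{1}{20}\min\{d,\g\}$. Consider the Lipschitz functions
\[
M(t):=\max_X(\phi_t-\theta t-\psi_k^+), \qquad m(t):=\min_U(\phi_t-\theta t-\psi_k^-), \qquad D:=M-m.
\]
By (2), $\psi_k^++(\theta+\s)t$ is a supersolution on $X \times \R$, and $\psi_k^++(\theta-2\s)t$ is a supersolution on $(X \backslash K) \times \R$. So Lemma \ref{comp} (1) gives $M' \leq \s$, and $M' \leq -2\s$ on the open set of times at which the maximum is not attained on $K$. These inequalities hold in the viscosity sense, and hence almost everywhere. Likewise $m' \geq -\s$, and $m' \geq 2\s$ when the minimum is not attained on $K$. Let $\cT$ be the set of times at which both extrema are attained on $K$. Then
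\begin{equation} \label{Dder}
D' \leq 2\s \ \text{ a.e.}, \qquad D' \leq -\s \ \text{ a.e. outside } \cT.
\end{equation}

Next let $t_0 \in \cT$ with $t_0 \geq 2$ and $D(t_0-2) \geq d$. Lemma \ref{dich} applies with
\[
a=m(t_0-2)-3\s-\d, \qquad b=M(t_0-2)+3\s+\d.
\]
Since $t_0 \in \cT$, we get $m(t_0) \geq a+\g-\d$ or $M(t_0) \leq b-\g+\d$. In both cases
\begin{equation} \label{Ddrop}
D(t_0) \leq D(t_0-2)-\g+5\s+2\d \leq D(t_0-2)-\tfrac{\g}{2}.
\end{equation}

Now let $t \geq 3$. If $[t-1,t]$ does not meet $\cT$, then $D(t) \leq D(t-1)-\s$. Otherwise pick $t_0 \in [t-1,t] \cap \cT$. If $D(t_0-2)<d$, then $D(t) \leq d+6\s \leq 2d$. If $D(t_0-2) \geq d$, then \eqref{Dder} and \eqref{Ddrop} give $D(t) \leq D(t-3)+2\s-\frac{\g}{2}$. Thus in all cases
\[
D(t) \leq \max\{2d, \ D(t-1)-\s, \ D(t-3)-\s\}.
\]
By iteration, $D(t) \leq 2d$ for all large $t$. For such $t$, the oscillation of $w$ on $K' \times [t,t+1]$ is at most $D(t)+2\s+2\d \leq 3d$. Since $d$ is arbitrary, the proof is complete.
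\end{proof}

%==============Section 6==========================
\section{The limit on K\"ahler surfaces} \label{surfaces}
From now on $n=2$ and $[\a] \cdot [\hat{F}]>0$. Let $\phi_*$ be the smooth function with $\max_X\phi_*=0$ for which $\a \wedge F_{\phi_*}$ is a constant multiple of $\a^2$. The constant is positive, so
\begin{equation} \label{theta0}
\theta_0:=\min_X\Theta_\a(\phi_*)>0.
\end{equation}

\subsection{Degenerate complex Monge--Amp\`ere equation}
We review the construction of \cite{DMS23} and record the properties that we need. The function
\[
c \mapsto \vol(c[\a]+[\hat{F}])-(1+c^2)[\a]^2
\]
is continuous \cite{Bou02}. It is negative for $c \ll 0$, and equals $2c[\a] \cdot [\hat{F}]+[\hat{F}]^2-[\a]^2>0$ for $c \gg 0$. So there is $\theta \in (0,\pi)$ satisfying \eqref{deftheta}. We fix one; its uniqueness is also a consequence of Theorem \ref{surf} (2). Put
\[
\hat{\Omega}:=\cot\theta \, \a+\hat{F}, \qquad \mu:=(1+\cot^2\theta)\a^2.
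\]

The class $[\hat{\Omega}]$ is big. By \cite{Bou04} it has a Zariski decomposition $[\hat{\Omega}]=P+[N]$. Here $P$ is nef, $N$ is an effective $\R$-divisor, $P \cdot [N]=0$ and $P^2=\vol([\hat{\Omega}])=\int_X\mu$. Moreover, every closed positive current in $[\hat{\Omega}]$ dominates $N$.

\begin{lem} \label{curves}
There are only finitely many irreducible curves $C_i$ with $P \cdot [C_i]=0$, and their intersection matrix is negative definite. There is a divisor $E=\sum_ia_iC_i$ with all $a_i>0$ such that $P-[E]$ is a K\"ahler class.
\end{lem}
\begin{proof}
By \cite[Proposition 4.5]{SW08}, we can write $P=\Upsilon+[R]$ with $\Upsilon$ K\"ahler and $R$ an effective $\R$-divisor. Every $C_i$ is a component of $R$. By the Hodge index theorem, a non-zero effective combination of the $C_i$ has negative square. As $[C_i] \cdot [C_j] \geq 0$ for $i \neq j$, the intersection matrix is negative definite, and the combination $E_0$ of the $C_i$ with $[E_0] \cdot [C_j]=-1$ for all $j$ has positive coefficients.

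Let $\e>0$ be small. The class $P-\e[E_0]$ is positive on each component of $R$. It is positive on all other curves because $\Upsilon-\e[E_0]$ is K\"ahler. Its square and its product with $[\a]$ are positive. So it is K\"ahler by the Nakai--Moishezon criterion \cite{Buc99,Lam99}, and we take $E=\e E_0$.
\end{proof}

Put $Y:=\bigcup_iC_i$ and $U:=X \backslash Y$. The set $U$ is connected, and $N$ is supported on $Y$. By \cite[Theorems 3.1, 4.1 and 5.1]{BEGZ10}, the nef and big class $P$ contains a unique closed positive current $T$ with non-pluripolar square $\mu$. It has minimal singularities, and it is smooth on the ample locus of $P$, which contains $U$ by Lemma \ref{curves}. As in \eqref{defFinfty}, let $\psi$ be an $\hat{\Omega}$-PSH function with $\hat{\Omega}+\dd\psi=T+N$. We will use the following properties.
\begin{itemize}
\item[(a)] $\psi$ is smooth and $\Theta_\a(\psi)=\theta$ on $U$. This follows from \eqref{MAid} and \eqref{Gamma}.
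\item[(b)] Every $\hat{\Omega}$-PSH function $u$ satisfies $u \leq \psi+C$ for some $C$. Indeed, $\hat{\Omega}+\dd u-N$ is a positive current in $P$.
\item[(c)] $\int_UT \wedge \a=P \cdot [\a]$. Indeed, for each $\tau \in (0,1]$ the class $P$ contains the sum of a K\"ahler form and $\tau E$. So the generic Lelong numbers of $T$ along the $C_i$ vanish, and $T$ has no mass on $Y$ by Siu's theorem.
\end{itemize}

We also note that $[\hat{\Omega}]^2=P^2+[N]^2$ can be rewritten as
\[
2(\cot\theta-\cot\hat{\Theta}) \, [\a] \cdot [\hat{F}]=[N]^2.
\]
Thus $\theta \geq \hat{\Theta}$, with equality exactly when $N=0$, and then $\cot\hat{\Theta}[\a]+[\hat{F}]$ is nef. Conversely, if this class is nef, then $\hat{\Theta}$ satisfies \eqref{deftheta}.

\subsection{A strict subsolution near the curves}
The point of the next lemma is that the loss in (3) is arbitrarily small compared with the gain in (2). This is where we use $P \cdot [E]=0$.

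\begin{lem} \label{lyap}
For every $\e \in (0,1)$ there are $\b>0$, a compact set $K_0 \subset U$, and an $\hat{\Omega}$-PSH function $\chi$, smooth on $U$, such that:
\begin{enumerate}
\item $\hat{\Omega}+\dd\chi \geq \b\a$ on $X$, and $\chi-\psi \to -\infty$ along $Y$;
\item $F_\chi-\b\a \in \Gamma_\theta$ on $U \backslash K_0$;
\item $\Delta_\eta(\chi-\psi) \geq -\e\b$ on $U$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\d>0$ such that $P-[E]-2\d[\a]$ is K\"ahler. For $\tau \in (0,1]$ put $\b:=\tau\d$. The class $P_\tau:=P-\tau[E]-2\b[\a]$ is K\"ahler, and since $P \cdot [E]=0$,
\[
P_\tau^2=P^2-4\b P \cdot [\a]+O(\b^2).
\]
Let $\e':=\frac{1}{2}\e\sin\theta$. By (c) there is $f \in C_c^\infty(U)$ with
\[
0 \leq f\mu \leq T \wedge \a, \qquad \int_Xf\mu \geq P \cdot [\a]-\frac{\e'}{4}P^2.
\]
Then
\[
\int_X(1-2\b f)^2\mu \leq P_\tau^2+\e'\b P^2+O(\b^2).
\]
Define $c_\tau>0$ by requiring that $g:=c_\tau(1-2\b f)$ satisfy $\int_Xg^2\mu=P_\tau^2$. Then $c_\tau \geq 1-\frac{1}{2}\e'\b-O(\b^2)$. So we can fix $\tau$ so small that
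\begin{equation} \label{glower}
g \geq 1-2\b f-\e'\b>0.
\end{equation}
By Yau's theorem \cite{Yau78} there is a K\"ahler form $\omega \in P_\tau$ with $\omega^2=g^2\mu$. We define $\chi$ by
\[
\hat{\Omega}+\dd\chi=\omega+2\b\a+N+\tau E,
\]
and we put $K_0:=\supp f$.

The inequality in (1) is clear. Let $\chi'$ be a potential for the sum of $N+\frac{\tau}{2}E$ and a K\"ahler form in $P-\frac{\tau}{2}[E]$. Then $\chi-\chi'$ has logarithmic poles along all of $Y$, and $\chi' \leq \psi+C$ by (b). This proves (1).

On $U$ we have $\cot\theta \, \a+F_\chi-\b\a=\omega+\b\a>0$. Outside $K_0$, Minkowski's determinant inequality and \eqref{glower} give
\[
\bigg(\frac{(\omega+\b\a)^2}{\a^2}\bigg)^{1/2} \geq \frac{1-\e'\b}{\sin\theta}+\b \geq \frac{1}{\sin\theta}.
\]
By \eqref{Gamma} this proves (2).

Finally, on $U$ the inequality of arithmetic and geometric means gives $T \wedge \omega \geq g\mu$. Hence
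\[
T \wedge \dd(\chi-\psi)=T \wedge (\omega+2\b\a-T) \geq (g+2\b f-1)\mu \geq -\e'\b\mu.
\]
Differentiating \eqref{MAid}, with $\theta$ in place of $\tau$, at $F_\psi$ we find
\[
\Delta_\eta(\chi-\psi)=\frac{2\sin\theta}{v} \cdot \frac{T \wedge \dd(\chi-\psi)}{\a^2} \geq -\frac{2\e'\b}{\sin\theta}=-\e\b. \qedhere
\]
\end{proof}

\subsection{Construction of the barriers}
Let $c_0$ be as in Lemma \ref{shift}, and fix $\b,K_0,\chi$ from Lemma \ref{lyap} with $\e=c_0/8$. For small $s>0$ we set
\[
\s:=\frac{c_0\b s}{4}, \qquad \psi_s^-:=\psi+s(\chi-\psi), \qquad \tilde{\psi}_s:=\psi-s(\chi-\psi).
\]

\begin{lem} \label{lower}
For all small $s>0$ we have
\begin{align*}
&\Theta_\a(\psi_s^-)>\theta-\s, & &\Theta_\a(\tilde{\psi}_s)<\theta+\s & &\text{on } K_0,\\
&\Theta_\a(\psi_s^-) \geq \theta+4\s, & &\Theta_\a(\tilde{\psi}_s)<\theta-4\s & &\text{on } U \backslash K_0.
\end{align*}
\end{lem}
\begin{proof}
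On $K_0$ we have $\Theta_\a(\psi \pm s(\chi-\psi))=\theta \pm s\Delta_\eta(\chi-\psi)+O(s^2)$, and $s\Delta_\eta(\chi-\psi) \geq -\frac{\s}{2}$. This gives the first line.

On $U \backslash K_0$, the convexity of $\Gamma_\theta$ gives $F_{\psi_s^-}-s\b\a \in \Gamma_\theta$. So $\Theta_\a(\psi_s^-) \geq \theta+4\s$ by Lemma \ref{shift} (1). Suppose that $\Theta_\a(\tilde{\psi}_s) \geq \theta-4\s$ at a point of $U \backslash K_0$. By the same lemma, $F_{\tilde{\psi}_s}+s\b\a$ lies in the interior of $\Gamma_\theta$ there. Since
\[
(1+s)F_\psi=(F_{\tilde{\psi}_s}+s\b\a)+s(F_\chi-\b\a),
\]
so does $F_\psi$. This contradicts $\Theta_\a(\psi)=\theta$.
\end{proof}

The functions $\psi_s^-$ will be our lower barriers. We cannot use $\tilde{\psi}_s$ as upper barriers, since they may still tend to $-\infty$ along $N$. We use them instead to show that a bounded supersolution exists, by the vanishing discount method from the theory of ergodic problems. Fix a compact neighborhood $K$ of $K_0$ in $U$.

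\begin{lem} \label{upper}
For all small $s>0$ there is $\psi_s^+ \in C^0(X)$ with $\Theta_\a(\psi_s^+) \leq \theta+\s$ on $X$ and $\Theta_\a(\psi_s^+) \leq \theta-2\s$ on $X \backslash K$, such that $\psi_s^+ \to \psi$ locally uniformly on $U$ as $s \to 0$.
\end{lem}
\begin{proof}
Choose $h \in C^0(X)$ with $\theta-2\s \leq h \leq \theta+\s$, such that $h=\theta+\s$ on $K_0$ and $h=\theta-2\s$ outside $K$. By Lemma \ref{lower},
\begin{equation} \label{strict}
\Theta_\a(\tilde{\psi}_s)<h \quad \text{on } U.
\end{equation}
For $\d>0$, let $u_\d$ be the solution to $\Theta_\a(u_\d)=h+\d u_\d$ given by Lemma \ref{discount}.

\smallskip
{\it Step 1. For fixed $s$, we have $u_\d \leq 0$ for all small $\d$.}

Otherwise $\max_Xu_\d>0$ along a sequence $\d \to 0$. Then $\bar{u}_\d:=u_\d-\max_Xu_\d$ satisfies $\Theta_\a(\bar{u}_\d) \geq h+\d\bar{u}_\d$. The upper relaxed limit $\bar{u}$ of this sequence satisfies $\max_X\bar{u}=0$ and $\Theta_\a(\bar{u}) \geq h \geq \theta-2\s$. By \eqref{Gamma} and Lemma \ref{shift} (2), $\bar{u}$ is quasi-plurisubharmonic and
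\[
\hat{\Omega}+\dd\bar{u} \geq -\frac{2\s}{c_0}\a=-\frac{s\b}{2}\a.
\]
By Lemma \ref{lyap} (1), the function $(\bar{u}+\frac{s}{2}\chi)/(1+\frac{s}{2})$ is $\hat{\Omega}$-PSH. So (b) gives
\[
\bar{u}-\tilde{\psi}_s \leq \frac{s}{2}(\chi-\psi)+C \quad \text{on } U.
\]
The right hand side tends to $-\infty$ along $Y$, and $\bar{u}$ is finite almost everywhere. Hence $\bar{u}-\tilde{\psi}_s$ attains a finite maximum at a point of $U$. There $\Theta_\a(\tilde{\psi}_s) \geq h$, contradicting \eqref{strict}.

\smallskip
{\it Step 2. Definition of $\psi_s^+$.}

By \eqref{theta0}, the function $\phi_*+\d^{-1}(\theta_0-\theta-\s)$ is a subsolution to the equation for $u_\d$. So it lies below $u_\d$, and
\[
h+\d u_\d \geq \theta_0-3\s+\d\min_X\phi_*.
\]
For each small $s$ we can therefore fix $\d=\d(s)$ such that $\frac{\theta_0}{2} \leq \Theta_\a(u_\d) \leq h$. We set
\[
\psi_s^+:=u_\d-\min_U(u_\d-\psi_s^-).
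\]
The minimum is attained at some $x_s \in U$, since $\psi_s^- \to -\infty$ along $Y$. The required inequalities follow from $\Theta_\a(\psi_s^+) \leq h$.

\smallskip
{\it Step 3. Convergence.}

At $x_s$ we have $\Theta_\a(\psi_s^-) \leq h \leq \theta+\s$. So $x_s \in K_0$ by Lemma \ref{lower}. Moreover,
\begin{equation} \label{below}
\psi_s^+-\psi \geq s(\chi-\psi) \quad \text{on } U, \quad \text{with equality at } x_s.
\end{equation}
Thus along any sequence $s \to 0$, Lemma \ref{smp} applies to $\psi_s^+-\psi+\s t$ with $G=G^+$. It shows that $\psi_s^+ \to \psi$ in measure on compact subsets of $U$.

The functions $\psi_s^+$ are all $(\cot\frac{\theta_0}{2} \, \a+\hat{F})$-PSH. Such functions form a compact set in $L^1(X)$ modulo constants, so $\psi_s^+ \to \psi$ in $L^1(X)$. Since $\psi$ is continuous on $U$, Hartogs' lemma gives $\limsup_{s \to 0}\sup_{K_1}(\psi_s^+-\psi) \leq 0$ for every compact $K_1 \subset U$. Together with \eqref{below}, this proves the locally uniform convergence.
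\end{proof}

\subsection{Completion of the proof of Theorem \ref{surf}}
By Lemmas \ref{lower} and \ref{upper}, the functions $\psi_s^\pm$, $s \to 0$, satisfy the assumptions of Proposition \ref{criterion}. So for every weak LBMCF, the oscillation of $w=\phi-\psi-\theta t$ on $K_1 \times [t-1,t]$ tends to zero for every compact $K_1 \subset U$. By Theorem \ref{small}, near any compact subset of $U$ the function $w$ is smooth for large $t$, with uniform bounds for all derivatives. By interpolation, all its derivatives of positive order in space and time tend to zero there. Fix $x_* \in U$ and put $c(t):=\phi_t(x_*)-\psi(x_*)$. Since $\p_tw=\Theta_\a(\phi_t)-\theta$, we obtain (2).

To prove (1), consider first the weak LBMCF $\phi_t'$ starting from $\phi_*$, with the corresponding constants $c'(t)$. By \eqref{theta0} and Theorem \ref{ltime} (3), the functions $\phi_t'-c'(t)$ are $(\cot\theta_0 \, \a+\hat{F})$-PSH. They converge to $\psi$ locally uniformly on $U$, and hence in $L^1(X)$ by compactness. For a general weak LBMCF, the difference
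\[
(\phi_t-c(t))-(\phi_t'-c'(t))
\]
is bounded by $2\|\phi_0-\phi_*\|_{C^0}$ by Theorem \ref{ltime} (1), and it tends to zero on $U$. So it tends to zero in $L^1(X)$ by dominated convergence. This proves (1). \qed

%==============References==========================
\end{document}
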